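\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\Proba}{\mathsf{P}}
\newcommand{\rt}{\mathsf{t}}
\newcommand{\rn}{\mathsf{n}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mm}{\mathbf{m}}

\begin{document}

\title{Sub-Power Law Growth of the Wave Packet Moments in Nonlinear Disordered Stark Ladders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that all moments of an initially localized wave packet grow more slowly than any power of time in the disordered nonlinear Schr\"odinger chain with a static field.
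This holds almost surely, for every nonzero field, every strength of the nonlinearity and every bounded, non-constant i.i.d.\ disorder, so the subdiffusive power law seen in simulations cannot be asymptotic.
For an arbitrary bounded potential in place of the disorder, the second moment is at most of order $t^{2/3}$, and in the clean ladder the participation number is at most of order $(\ln t)^2$.
\end{abstract}

\section{Introduction}

A wave on a one-dimensional lattice can be localized by disorder, and it can be localized by a static field.
In both cases, it is a long-standing question how far the wave travels once a nonlinearity is switched on.
This paper treats the discrete nonlinear Schr\"odinger (DNLS) chain with both a field and disorder, known as the nonlinear disordered Stark ladder.
It models a Bose--Einstein condensate in a tilted optical lattice, or light in an array of waveguides with a gradient of refractive index.

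Spreading is usually measured by the moments and by the participation number of the normalized wave function,
\[
    q_p(t) = \sum_{x\in\Z}|x|^p|\psi_x(t)|^2,
    \qquad
    r_2(t) = \Big(\sum_{x\in\Z}|\psi_x(t)|^4\Big)^{-1}.
\]
Simulations point to power laws.
For the disordered ladder, Garc\'ia-Mata and Shepelyansky \cite{GS} find $q_2(t)\sim t^{\alpha}$ up to $t=10^8$, with $\alpha$ between $0.24$ and $0.30$, close to the value found without field \cite{PS}.
They argue that this growth is unlimited, with theoretical exponent $2/5$.
For the clean ladder, the exponents $0.38$ and $1/2$ are reported in \cite{KKF} and \cite{KGK}.

Much less has been proved.
The linear ladder is well understood, see \cite{Aloisio} and the references there, and interacting quantum particles in a field are studied in \cite{DHLV,SKK}.
For the nonlinear disordered ladder, the closest result known to us is that of Hu and Sun \cite{HS}, who construct special, quasi-periodic solutions with bounded moments when the hopping and the nonlinearity are small.
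The chain without field has a larger literature, reviewed in \cite{FKS}.
There, localization is known over long but finite times at weak coupling \cite{WZ,CSZ}.
Bourgain and Wang \cite{BW} obtained a power-law bound on $q_2(t)$ for all times when the nonlinear coupling is small and decays in space, and a power-law bound without this decay was announced in \cite{CS}.

Our starting point is the work of De Roeck, Giacomin, Hannani and Huveneers \cite{DGHH}.
For a disordered chain with neither field nor linear hopping, they prove that the maximum of the packet decays more slowly than any power of time, at any energy.
Their idea is that the small parameter need not be assumed: by the time the maximum has become small, the nonlinearity is weak, and the current through a non-resonant point is a time derivative up to a very high order.
They also explain why this gives no bound on $q_2(t)$.
A lump of large amplitude could wander away without spreading, and perturbation theory would never apply to it.

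We show that a static field, however weak, removes this obstruction.
It was noted in \cite{GS} that energy conservation keeps the packet from drifting as a whole.
This is not enough, since several lumps could move apart while exchanging energy through a dilute background, and we need a local version of the observation.
Let $K_y$ be the energy to the right of the site $y$, counted from the level of the ladder at $y$.
Up to local corrections, $K_y$ is a convex function of $y$ whose second derivative is proportional to the density.
Now lower a wide parabola onto its graph.
At a point of contact the second derivative is small, so that \emph{the density is small there, whatever it is elsewhere}.
The idea of \cite{DGHH} then applies at this point and shows that $K_y$ hardly moves.
The parabola is thus almost never pushed up, and this confines the packet.

As a result, we bound all moments by $t^{o(1)}$, with no smallness assumption on the hopping, the nonlinearity or the data.
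Since the hopping is arbitrary, the small denominators are combinations of the true eigenvalues of the ladder.
We control them through the far tails of the eigenfunctions, which works even for Bernoulli disorder.
The same circle of ideas gives two further bounds that require no disorder.

Several ingredients come from elsewhere.
The expansion of the current, and the use of time reversal in it, follow \cite{DGHH,Huveneers,DHP}.
The role of the dipole moment in slowing down tilted systems is familiar in physics, see e.g.\ \cite{GuardadoSanchez}.
Comparison at a point of contact is the basic device of viscosity solutions \cite{CIL}, and integrating a density twice to obtain a maximum principle is classical for the porous medium equation \cite{Vazquez}.
Acting on eigenvalues through distant sites appears in \cite{FKS08,Imbrie}, and the reduction to Bernoulli variables is standard \cite{AGKW}.
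For the clean ladder we use Neishtadt's averaging scheme \cite{Neishtadt}, together with an energy argument reminiscent of the self-trapping theorem of \cite{Kopidakis}.

\section{Model and Results}

Let $F>0$, $W>0$, $g\in\R$ and $\omega\in\Omega=[-W,W]^{\Z}$.
We study the equation
\begin{equation}\label{eq: dnls}
    \imag\frac{\dd\psi_x}{\dd t} = (h\psi)_x+g|\psi_x|^2\psi_x,
    \qquad
    (h\psi)_x = -\psi_{x+1}-\psi_{x-1}+(Fx+\omega_x)\psi_x,
\end{equation}
for $x\in\Z$ and $t\ge0$.
The $\ell^2$ norm is conserved, and we always take $\|\psi(0)\|_2=1$, which is no restriction as $g$ is arbitrary.
The solution is global, and $q_p(t)$ is finite for all $t$ if $q_p(0)$ is.
Indeed, the diagonal part of $h$ generates isometries of the weighted $\ell^2$ spaces, while the other terms are locally Lipschitz there and, since $|\psi_x|\le1$, grow at most linearly.

Our main result is
\begin{theorem}\label{th: main}
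    Let $(\omega_x)_{x\in\Z}$ be i.i.d., with values in $[-W,W]$ and not almost surely constant.
    There is a random variable $\rt^*\ge16$, with finite moments of all orders, that depends neither on $g$ nor on the initial condition and has the following property.
    For all $g\in\R$, $p\ge2$ and $Q>0$, there is a deterministic number $C$ such that every solution with $q_p(0)\le Q$ satisfies
    \[
        t\ge\rt^*
        \qquad\Rightarrow\qquad
        q_p(t)\le\exp\big(C\sqrt{\ln t}\,\ln\ln t\big).
    \]
\end{theorem}

Without randomness, resonances may be exact. Spreading is nevertheless subdiffusive:
\begin{theorem}\label{th: deterministic}
    Given $F,W,g,Q$, there is $C$ such that, for every $\omega\in\Omega$, every solution with $q_2(0)\le Q$ and every $t\ge0$,
    \[
        q_2(t)\le C(1+t)^{2/3}.
    \]
\end{theorem}

\begin{theorem}\label{th: clean}
    Let $\omega=0$. Given $F,g$, there is $C$ such that, for every solution and every $t\ge0$,
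    \[
        r_2(t)\le C\big(r_2(0)+\ln^2(2+t)\big).
    \]
\end{theorem}

\begin{remark}
    Theorem~\ref{th: main} covers all the parameters with nonzero field simulated in \cite{GS}.
    Since half of the mass lies in $|x|\le\sqrt{2q_2(t)}$, it also gives $r_2(t)\le t^{o(1)}$ and $\max_x|\psi_x(t)|\ge t^{-o(1)}$.
    Theorem~\ref{th: clean} does not exclude a power law for $q_2(t)$ in the clean ladder, but it shows that such a law cannot come from even spreading, for which $q_2\sim r_2^2$.
    A decrease of $r_2^2/q_2$ was indeed observed in \cite{KKF}.
\end{remark}

\begin{remark}
    We do not know whether these rates are sharp.
    The constants are not uniform as $F\to0$, and we prove nothing about the moments at $F=0$.
\end{remark}

Below, \emph{constants} are positive deterministic numbers that may depend on $F,W,g,p,Q$ and on the law of the disorder.
The letters $C$ and $c$ stand for large and small constants that may change from line to line, and intervals are intervals of $\Z$ when they index sites or modes.
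Except in Section~\ref{sec: clean}, we assume $q_p(0)\le Q$ with $p\ge2$.

It will be enough to look at the right half of the chain, because
\begin{equation}\label{eq: reflection}
    \psi_x\mapsto(-1)^x\,\overline{\psi_{-x}},\qquad \omega_x\mapsto-\omega_{-x},\qquad g\mapsto-g
\end{equation}
maps solutions of \eqref{eq: dnls} to solutions.

\section{A Priori Bounds}

The estimates in this section and in the next one are uniform in $\omega\in\Omega$.

\subsection{The Linear Ladder}

The first two items of the next lemma are standard. The last two are only needed in Section~\ref{sec: probability}.

\begin{lemma}\label{lem: linear}
    The operator $h$ has an orthonormal basis of real eigenvectors $(\varphi_j)_{j\in\Z}$, with eigenvalues $(E_j)_{j\in\Z}$.
    There are constants $\gamma,\alpha,c,C$ and an integer $r_0\ge2$, depending only on $F$ and $W$, such that:
    \begin{enumerate}
        \item $\gamma\le E_{j+1}-E_j\le C$ and $|\varphi_j(x)|\le C\ed^{-10|x-j|}$.
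        \item $|E_j(\omega)-E_j(\omega')|\le C\sum_x\ed^{-10|x-j|}|\omega_x-\omega'_x|$.
        \item For $r\ge r_0$, we have $|\varphi_j(j+r)|\ge r^{-Cr}$ and $|\varphi_j(j+r+1)|\le (C/r)|\varphi_j(j+r)|$.
        \item For $r'\ge r\ge r_0$, the ratio $w_j(x)=\varphi_j(x)^2/\varphi_{j-1}(x)^2$ satisfies
        \[
            w_j(j+r')\ge c\,(r'/r)^\alpha\, w_j(j+r),\qquad w_j(j+r)\ge c\,r^\alpha .
        \]
    \end{enumerate}
\end{lemma}

\begin{proof}
    Let $X$ be the position operator.
    The operators $(1-s)FX+sh(\omega)$, with $s\in[0,1]$ and $\omega\in\Omega$, form a convex set of bounded perturbations of $FX$, and they have compact resolvent.
    Their eigenvalues are simple: this is clear for $s=0$, and for $s>0$ the Wronskian of two $\ell^2$ solutions is constant, hence zero.
    The eigenvalue $Fj$ of $FX$ therefore continues uniquely to the whole set, as a $1$-Lipschitz function for the operator norm.
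    This labels the eigenvalues of $h$ in increasing order, in such a way that
    \begin{equation}\label{eq: covariance}
        |E_j-Fj|\le W+2,\qquad E_{j+1}(\omega)=F+E_j(\omega_{\cdot+1}).
    \end{equation}

    Put $v_x=Fx+\omega_x-E_j=F(x-j)+O(1)$.
    If $r_0$ is large, the map $(s_x)\mapsto(1/(v_x-s_{x+1}))$ is a contraction on sequences $(s_x)_{x\ge j+r_0}$ with values in $[0,1/2]$.
    Its fixed point $s^j$ satisfies
    \begin{equation}\label{eq: ratio}
        \frac1{s^j_x}=v_x-s^j_{x+1},\qquad \frac1{2F(x-j)}\le s^j_x\le\frac2{F(x-j)}.
    \end{equation}
    The products of the $s^j_x$ form a decaying solution of the eigenvalue equation, so that $\varphi_j(x)=s^j_x\varphi_j(x-1)$ for $x\ge j+r_0$, again by the Wronskian.
    The same holds to the left of $j-r_0$, up to signs, and in between the eigenvalue equation is a recursion with bounded coefficients.
    Hence $|\varphi_j(x)|\le C|\varphi_j(j+r_0)|\ed^{-10|x-j|}$ for all $x$.
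    This gives the decay in item 1 and, as $\varphi_j$ is normalized, $|\varphi_j(j+r_0)|\ge c$.
    Item 3 now follows from \eqref{eq: ratio}, and item 2 from $\partial E_j/\partial\omega_x=\varphi_j(x)^2$.

    By item 2, the positive function $E_1-E_0$ is continuous on $\Omega$ for the product topology.
    By compactness it is bounded below by some $\gamma>0$, and \eqref{eq: covariance} completes item 1.

    The contraction above preserves order and is increasing in $E_j$.
    Thus $s^j_x\ge s^{j-1}_x$ for $x\ge j+r_0$, and \eqref{eq: ratio} gives $1/s^{j-1}_x-1/s^j_x\ge\gamma$.
    It follows that
    \[
        \frac{w_j(x)}{w_j(x-1)}=\Big(\frac{s^j_x}{s^{j-1}_x}\Big)^2\ge\Big(1+\frac{\gamma}{2F(x-j)}\Big)^2 .
    \]
    Taking products and using $w_j(j+r_0)\ge\varphi_j(j+r_0)^2\ge c$, we get item 4.
\end{proof}

We write $\psi=\sum_ja_j\varphi_j$. By item 1 and the Cauchy--Schwarz inequality,
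\begin{equation}\label{eq: sites and modes}
    |\psi_x|^2\le C\sum_j\ed^{-10|x-j|}|a_j|^2,\qquad
    |a_j|^2\le C\sum_x\ed^{-10|x-j|}|\psi_x|^2 .
\end{equation}
In particular, $\sum_j|j|^p|a_j(0)|^2\le C$ and
\begin{equation}\label{eq: right moment}
    \sum_{x>0}x^p|\psi_x|^2\le C+C\sum_{j>0}j^p|a_j|^2 .
\end{equation}
With $V(j_1,\dots,j_4)=\sum_x\varphi_{j_1}(x)\cdots\varphi_{j_4}(x)$, the equation of motion reads
\begin{equation}\label{eq: modes}
    \frac{\dd a_j}{\dd t}=-\imag E_ja_j-\imag g\sum_{j_2,j_3,j_4}V(j,j_2,j_3,j_4)\,\overline a_{j_2}a_{j_3}a_{j_4}.
\end{equation}

\subsection{The Energy Beyond a Point and Its Current}

For $y\in\Z$, define
\begin{equation}\label{eq: K}
    K_y=\sum_{j>y}(E_j-E_y)|a_j|^2+\frac g2\sum_{x>y}|\psi_x|^4,
    \qquad J_y=\frac{\dd K_y}{\dd t}.
\end{equation}
This is the energy to the right of $y$ minus $E_y$ times the mass to the right of $y$.
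As both mass and energy are locally conserved, $J_y$ is concentrated near $y$.
It is also quartic, and its size does not grow with $y$:

\begin{lemma}\label{lem: current}
    We have $J_y=\sum J_y(j_1,\dots,j_4)\,\overline a_{j_1}\overline a_{j_2}a_{j_3}a_{j_4}$.
    The coefficients are purely imaginary, change sign under $(j_1,j_2)\leftrightarrow(j_3,j_4)$, and are bounded by $C\exp(-\sum_l|j_l-y|)$.
    Consequently,
    \begin{equation}\label{eq: bound J}
        |J_y|\le C\Big(\sum_j\ed^{-|j-y|}|a_j|^2\Big)^2 .
    \end{equation}
\end{lemma}

\begin{proof}
    The linear part of the dynamics preserves each $|a_j|$, and the nonlinear part preserves each $|\psi_x|$.
    Let $\sigma=(1,1,-1,-1)$.
    Differentiating term by term, which is allowed since $q_2$ is finite, and using $\sum_l\sigma_l=0$, we find
    \[
        J_y(j_1,\dots,j_4)=\frac{\imag g}2\sum_x\varphi_{j_1}(x)\cdots\varphi_{j_4}(x)
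        \sum_{l=1}^4\sigma_l\,(E_{j_l}-E_y)\big(1_{\{x>y\}}-1_{\{j_l>y\}}\big).
    \]
    The first two properties can be read off this formula.
    Let $S=\sum_l|x-j_l|$.
    The term $l$ vanishes unless $y$ lies between $x$ and $j_l$.
    In that case $|E_{j_l}-E_y|\le CS$ and $|x-y|\le S$, so that $|j_1-y|+\dots+|j_4-y|\le5S$.
    The product of eigenfunctions is at most $C\ed^{-10S}$ and $\sum_xS\ed^{-5S}\le C$, which gives the bound on the coefficients.
    The Cauchy--Schwarz inequality then yields \eqref{eq: bound J}.
\end{proof}

We measure the tail of the initial condition by the bounded, decreasing function
\[
    \theta(r)=\ed^{-r}+\sum_{|j|>r}|j|\,|a_j(0)|^2,\qquad r\ge0 .
\]
From \eqref{eq: sites and modes}, \eqref{eq: K} and $|J_y|\le C$, we get
\begin{equation}\label{eq: a priori K}
    K_y(0)\le C\theta(y/2)\quad(y\ge0),
    \qquad
    -C\le K_y(t)\le C(1+|y|+t)\quad(y\in\Z).
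\end{equation}

\section{Comparison with a Parabola}

Given an integer $D\ge1$, we call $\cY\subset\Z$ \emph{$D$-dense} if it meets every set of $D$ consecutive integers.
We also define the local mass
\[
    \mu_y=\sum_j2^{-|j-y|/(3D)}|a_j|^2 .
\]

\subsection{Points of Contact Have Low Density}

The next lemma is a statement at fixed time. It is the source of our small parameter.

\begin{lemma}\label{lem: contact}
    There are a constant $C$ and an integer constant $D_0\ge2$ such that the following holds.
    Let $D\ge D_0$, let $\cY$ be $D$-dense, let $\epsilon\ge0$, and let $P(E)=\zeta(E-E_*)^2$ with $\zeta>0$ and $E_*\in\R$.
    If $y\in\Z$ satisfies
    \begin{equation}\label{eq: contact}
        K_z-P(E_z)\le K_y-P(E_y)+\epsilon\qquad\text{for all }z\in\cY,
    \end{equation}
    then $\mu_y\le C(\zeta D+\epsilon)$.
\end{lemma}

\begin{proof}
    For $i\ge1$, let $M_i=\sum_{|j-y|\le3iD}|a_j|^2$, and let $S=\sum_{i\ge1}2^{-i}M_i$.
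    Exchanging the sums shows that $\mu_y\le S\le1$.

    Fix $i\ge1$ and choose $z_\pm\in\cY$ with $(3i+1)D\le\pm(z_\pm-y)<(3i+2)D$.
    Write $E_y=\lambda_-E_{z_-}+\lambda_+E_{z_+}$ with $\lambda_-+\lambda_+=1$.
    By Lemma~\ref{lem: linear}, $\lambda_\pm\ge c$.
    Averaging \eqref{eq: contact} over $z_\pm$ with these weights gives
    \begin{equation}\label{eq: second difference}
        \lambda_-K_{z_-}+\lambda_+K_{z_+}-K_y
        \le\zeta(E_y-E_{z_-})(E_{z_+}-E_y)+\epsilon
        \le C\zeta i^2D^2+\epsilon .
    \end{equation}
    The quadratic part of $K$ contributes $\sum_j\Theta(E_j)|a_j|^2$ to the left-hand side, where $\Theta$ is the tent function
    \[
        \Theta(E)=\max\big\{0,\ \min\{\lambda_-(E-E_{z_-}),\,\lambda_+(E_{z_+}-E)\}\big\}.
    \]
    Since $\Theta(E_j)\ge cD$ for $|j-y|\le3iD$, this contribution is at least $cDM_i$.
    By $|\psi_x|\le1$ and \eqref{eq: sites and modes}, the contribution of the quartic part is bounded in absolute value by
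    \[
        C\sum_{|x-y|\le3(i+1)D}|\psi_x|^2\le C\sum_{l\ge1}4^{-l}M_{i+l},
    \]
    with $C$ independent of $D$. Therefore
    \[
        cDM_i\le C\zeta i^2D^2+\epsilon+C\sum_{l\ge1}4^{-l}M_{i+l}.
    \]
    Multiplying by $2^{-i}$ and summing over $i$ gives $cDS\le C\zeta D^2+\epsilon+CS$.
    For $D_0$ large, the last term is absorbed by the left-hand side.
\end{proof}

\subsection{A Maximum Principle}

It follows that we only need to control the current where the density is low, and only up to the derivative of a small function.

\begin{proposition}\label{pro: maximum principle}
    There are constants $C_0$ and $C$ such that the following holds.
    Let $D\ge D_0$ and $R\ge D^2$ be integers, let $\cY$ be $D$-dense, and let $T>0$, $\eta\ge0$ and $0\le\epsilon\le1$.
    For $y\in\cY$, let $v_y:[0,T]\to[-\epsilon,\epsilon]$ be Lipschitz.
    Assume that, whenever $y\in\cY$ and $t\in(0,T)$ satisfy
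    \begin{equation}\label{eq: low density}
        |y|\le C_0(R+T)\qquad\text{and}\qquad\mu_y(t)\le C_0(D/R+\epsilon),
    \end{equation}
    the function $K_y+v_y$ is differentiable at $t$, with derivative at most $\eta$.
    Then, for all $y\in\cY$ and $t\in[0,T]$,
    \[
        K_y(t)\le C\,\frac{(y-R)^2}R+C\theta(R/4)+2\epsilon+\eta t .
    \]
\end{proposition}

\begin{proof}
    Let $P(E)=A(E-E_R)^2/R$.
    For $y<R/2$, we have $1+|y|\le2(R-y)\le4(R-y)^2/R$.
    By \eqref{eq: a priori K}, we can thus fix the constant $A$ so that $K_y(0)\le P(E_y)$ for all such $y$.
    Define
    \[
        G(t)=\sup_{y\in\cY}\big(K_y(t)+v_y(t)-P(E_y)\big).
    \]
    Using the first bound in \eqref{eq: a priori K} for $y\ge R/2$, we get $G(0)\le C\theta(R/4)+\epsilon$.

    A point of $\cY\cap[R,R+D)$ shows that $G(t)\ge-C$.
    By the second bound in \eqref{eq: a priori K}, if $C_0$ is large, the points with $|y|>C_0(R+T)$ do not contribute to the supremum for $t\le T$.
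    So $G$ is a maximum of finitely many Lipschitz functions, and it is Lipschitz on $[0,T]$.

    Let $t\in(0,T)$ be a point of differentiability of $G$, and let $y$ attain the maximum at time $t$.
    Then \eqref{eq: contact} holds with $2\epsilon$ in place of $\epsilon$ and $\zeta=A/R$.
    By Lemma~\ref{lem: contact}, \eqref{eq: low density} holds if $C_0$ is large.
    The function $G-K_y-v_y$ has a minimum at $t$, hence $G'(t)=(K_y+v_y)'(t)\le\eta$.
    We conclude that $G(t)\le G(0)+\eta t$ on $[0,T]$, which gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{th: deterministic}}

Take $p=2$, and apply Proposition~\ref{pro: maximum principle} with $\cY=\Z$, $D=D_0$ and $\epsilon=0$.
By \eqref{eq: bound J}, $|J_y|\le C\mu_y^2$, so the assumption holds with $\eta=C/R^2$, for any $T$.
Evaluating at $y=R$, we get
\[
    K_R(t)\le C\theta(R/4)+Ct/R^2\qquad\text{for all }R\ge D_0^2 .
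\]
Let $R_1=D_0^2+\lceil t^{1/3}\rceil$.
For $0\le y<R_1$, the definition of $K$ gives $K_y(t)\le K_{R_1}(t)+CR_1\le CR_1$.
Moreover $\sum_{R\ge1}\theta(R/4)\le C$, because $q_2(0)\le Q$.
Hence
\[
    \sum_{y\ge0}K_y(t)\le CR_1^2+Ct/R_1\le C(1+t)^{2/3}.
\]
On the other hand, \eqref{eq: K} and $\sum_{x>0}x|\psi_x|^4\le q_2^{1/2}$ give
\[
    \sum_{y\ge0}K_y\ge\frac\gamma2\sum_{j>0}j^2|a_j|^2-Cq_2^{1/2}.
\]
By \eqref{eq: right moment} and the symmetry \eqref{eq: reflection}, we obtain $q_2(t)\le C(1+t)^{2/3}+Cq_2(t)^{1/2}$.
As $q_2(t)$ is finite, the theorem follows. \qed

\section{Probabilistic Bounds}\label{sec: probability}

Let the disorder now be as in Theorem~\ref{th: main}.
To improve on $\eta=C/R^2$, we will take for $\cY$ a set of non-resonant points, and we show here that there are enough of them.
The constants in this section do not depend on $g,p,Q$.
For a finitely supported $k\in\Z^\Z$, let
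\[
    \Delta(k)=\sum_jk_jE_j,\qquad |k|=\sum_j|k_j| .
\]

\subsection{Probability of Small Denominators}

The derivative of $\Delta(k)$ with respect to $\omega_x$ is $\sum_jk_j\varphi_j(x)^2$, and its terms may cancel.
Far to the right of the support of $k$, however, there is a block of sites on which a single term dominates.
In this block, each site has more influence than all the following ones together.

\begin{lemma}\label{lem: small denominator}
    There are constants $c_1,C,\Lambda,L_0$ such that the following holds.
    Let $L\ge L_0$ be an integer, let $0<|k|\le L$, and let $j^*$ be the largest point in the support of $k$.
    Freeze the variables $\omega_x$ with $x\notin[j^*+L,j^*+\Lambda L]$ at arbitrary values in $[-W,W]$.
    Then, with respect to the other variables,
    \[
        \Proba\big(|\Delta(k)|\le L^{-CL}\big)\le\ed^{-c_1L}.
    \]
\end{lemma}

\begin{proof}
    We write the proof for $j^*=0$; in general one shifts all indices.
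    Choose $b,\varrho>0$ such that two independent copies of $\omega_0$ differ by at least $b$ with probability $\varrho$.
    Let $\kappa=b/(32W)<1$ and $s=\lceil4/\alpha\rceil$.
    For an integer constant $\beta\ge2$, fixed below, set
    \[
        x_i=\beta^{2i}L,\qquad I_i=[\beta x_i,2\beta x_i],\qquad\Lambda=\beta^{2s},\qquad\Phi_j(x)=|k_j|\varphi_j(x)^2 .
    \]
    For $0\le i<s$ and $-s<\nu\le0$, let $\Omega_{i,\nu}$ be the set of $\omega\in\Omega$ such that
    \begin{equation}\label{eq: domination}
        \sum_{j\ne\nu}\Phi_j(x)\le\kappa\,\Phi_\nu(x)\qquad\text{for all }x\in I_i .
    \end{equation}
    Since $\Phi_0(x)>0$, this forces $k_\nu\neq0$.

    \emph{Step 1: the sets $\Omega_{i,\nu}$ cover $\Omega$.}
    Let $\omega\in\Omega$.
    For $x\ge L$ and $j\le-s$, item 4 of Lemma~\ref{lem: linear} gives $\varphi_j(x)^2/\varphi_0(x)^2\le(cL^\alpha)^{-|j|}\le L^{-2}$ if $L_0$ is large.
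    Hence
    \begin{equation}\label{eq: far modes}
        \sum_{j\le-s}\Phi_j(x)\le L^{-1}\Phi_0(x).
    \end{equation}
    At each of the $s+1$ points $x_0,\dots,x_s$, pick an index $j\in(-s,0]$ that maximizes $\Phi_j$.
    Some index $\nu$ is picked twice, say at $x_i$ and $x_{i'}$ with $i<i'$.
    For $x\in I_i$ and $l\in(-s,0]$, both $(x-l)/(x_i-l)$ and $(x_{i'}-l)/(x-l)$ are at least $\beta/3$.
    By item 4 again, we can fix $\beta$ so that
    \[
        \frac{w_l(x_i)}{w_l(x)}\le\frac\kappa{2s},\qquad\frac{w_l(x)}{w_l(x_{i'})}\le\frac\kappa{2s}.
    \]
    For $-s<j<\nu$, we then have
    \[
        \frac{\Phi_j(x)}{\Phi_\nu(x)}=\frac{\Phi_j(x_i)}{\Phi_\nu(x_i)}\prod_{l=j+1}^{\nu}\frac{w_l(x_i)}{w_l(x)}\le\frac\kappa{2s}.
    \]
    For $\nu<j\le0$, the same bound follows by comparing with $x_{i'}$ instead of $x_i$.
    In particular $\Phi_0(x)\le\Phi_\nu(x)$, and adding \eqref{eq: far modes} gives \eqref{eq: domination} for $L\ge2/\kappa$.

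    \emph{Step 2: separation of values.}
    Let $\omega,\omega'\in\Omega_{i,\nu}$ be distinct and equal outside $I_i$.
    Let $z$ be the leftmost site where they differ, and assume that $|\omega_z-\omega'_z|\ge b$.
    We claim that, for a suitable constant $C$,
    \begin{equation}\label{eq: separation}
        |\Delta'(k)-\Delta(k)|>2L^{-CL},
    \end{equation}
    where primes refer to $\omega'$.
    For $j\le0$, we have the identity
    \[
        (E'_j-E_j)\langle\varphi_j,\varphi'_j\rangle=\sum_{x\ge z}(\omega'_x-\omega_x)\varphi_j(x)\varphi'_j(x).
    \]
    By items 1 and 2 of Lemma~\ref{lem: linear}, $\|(h'-E'_j)\varphi_j\|_2\le C\ed^{-L}$.
    The other eigenvalues of $h'$ are at distance at least $\gamma$ from $E'_j$, so $1/2\le|\langle\varphi_j,\varphi'_j\rangle|\le1$.
    Let $\pi_j=|\varphi_j(z)\varphi'_j(z)|$.
    By item 3, the sites $x>z$ contribute at most $CL^{-2}\pi_j$ to the sum.
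    Therefore
    \[
        \tfrac b2\,\pi_j\le|E'_j-E_j|\le8W\pi_j .
    \]
    The Cauchy--Schwarz inequality and \eqref{eq: domination}, for both $\omega$ and $\omega'$, give $\sum_{j\ne\nu}|k_j|\pi_j\le\kappa|k_\nu|\pi_\nu$.
    Hence
    \[
        |\Delta'(k)-\Delta(k)|\ge\big(\tfrac b2-8W\kappa\big)|k_\nu|\pi_\nu\ge\tfrac b4\,\pi_\nu .
    \]
    As $z-\nu\le\Lambda L+s$, the lower bound in item 3 proves \eqref{eq: separation}.

    \emph{Step 3: counting.}
    Fix $i$ and $\nu$, and condition on $\omega$ outside $I_i$.
    For each $x\in I_i$, generate $\omega_x$ by drawing two independent copies and choosing between them with a fair coin.
    Call $x$ active if the two copies differ by at least $b$.
    Since $|I_i|\ge L$, Hoeffding's inequality shows that there are at least $\varrho L/2$ active sites, except with probability $\ed^{-cL}$.
    Condition further on all the copies and on the coins at the inactive sites.
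    By \eqref{eq: separation}, at most one outcome of the remaining coins gives a configuration in $\Omega_{i,\nu}$ with $|\Delta(k)|\le L^{-CL}$.
    By Step 1, the probability in the statement is thus at most $s^2(\ed^{-cL}+2^{-\varrho L/2})$.
\end{proof}

\subsection{Density of Non-Resonant Points}

Let $n\ge2$ be an integer, which will be the order of the perturbative expansion.
With a constant $C_1$ fixed in the next proposition, we set
\begin{equation}\label{eq: delta}
    \delta_n=\ed^{-C_1n\ln^2n},\qquad B_y=[y-n^3,y+n^3].
\end{equation}
Let $\cK_n(y)$ be the set of all $k$ supported in $B_y$ with $0<|k|\le2n+2$.
We call $y$ \emph{$n$-non-resonant} if $|\Delta(k)|\ge\delta_n$ for all $k\in\cK_n(y)$, and we define
\[
    \cY_n=\{y\in\Z: y\text{ is $n$-non-resonant}\}\cup\{y\in\Z:|y|>\ed^{n^3}\}.
\]
The second set is added for convenience; its points will be too far away to matter.

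\begin{proposition}\label{pro: non-resonant}
    For a suitable constant $C_1$, there is a random integer $\rn^*\ge2$ with $\Proba(\rn^*>n)\le C\ed^{-cn^4}$ such that $\cY_n$ is $n^7$-dense for all $n\ge\rn^*$.
\end{proposition}

\begin{proof}
    Let $n$ be large and $L=\lceil8n\ln n/c_1\rceil$, so that $2n+2\le L$ and $\Lambda L\le n^3$.
    Choose $C_1$ so that $2\delta_n\le L^{-CL}$, with $C$ as in Lemma~\ref{lem: small denominator}.
    Let $\omega^y$ be equal to $\omega$ on $[y-2n^3,y+2n^3]$ and to zero elsewhere.
    Let $\mathcal A_y$ be the event that $|\Delta(k)|>2\delta_n$ for the potential $\omega^y$ and all $k\in\cK_n(y)$.
    Since $|\cK_n(y)|\le(4n^3+3)^{2n+2}\le n^{7n}$, Lemma~\ref{lem: small denominator} gives
    \[
        \Proba(\mathcal A_y)\ge1-n^{7n}n^{-8n}\ge1/2 .
    \]
    By item 2 of Lemma~\ref{lem: linear}, passing from $\omega^y$ to $\omega$ changes these denominators by at most $Cn\ed^{-n^3}\le\delta_n$.
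    So $y$ is $n$-non-resonant on $\mathcal A_y$.

    Any $n^7$ consecutive integers contain at least $n^4/5$ points spaced by $5n^3$, and the corresponding events $\mathcal A_y$ are independent.
    The probability that $\cY_n$ is not $n^7$-dense is therefore at most $3\ed^{n^3}2^{-n^4/5}$.
    Summing over $n$ concludes the proof.
\end{proof}

\section{Approximate Fluctuation-Dissipation Decomposition}

We now apply the expansion of \cite{DGHH,Huveneers,DHP} to the current $J_y$.
As the interaction between modes has infinite range, we discard at each step the monomials that reach outside $B_y$.
Let
\[
    m_y=\max_{j\in B_y}|a_j|^2 .
\]

\begin{proposition}\label{pro: expansion}
    Let $n$ be larger than some constant, and let $y$ be $n$-non-resonant.
    There is a real polynomial $u_y$ in $(a_j,\overline a_j)_{j\in B_y}$ such that, at any time at which $m_y\le\delta_n^3$,
    \[
        |u_y|\le m_y^{3/2},\qquad\Big|\frac{\dd}{\dd t}(K_y+u_y)\Big|\le\delta_n^{\,n}.
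    \]
\end{proposition}

\begin{proof}
    Write $\delta=\delta_n$.
    We work with homogeneous polynomials $f=\sum f_{\mm,\mm'}\overline a^{\mm}a^{\mm'}$, where $\mm,\mm'$ are multi-indices, and with the norm
    \[
        \|f\|=\sum_{\mm,\mm'}|f_{\mm,\mm'}|\,\ed^{d(\mm,\mm')/2}.
    \]
    Here $d(\mm,\mm')$ is the largest distance from $y$ of a mode present in the monomial.
    Let $\Pi$ keep only the monomials with $d(\mm,\mm')\le n^3$.
    Since $|a_j|\le1$, we have the pointwise bounds
    \begin{equation}\label{eq: pointwise}
        |\Pi f|\le\|f\|\,m_y^{\deg(f)/2},\qquad|(1-\Pi)f|\le\|f\|\,\ed^{-n^3/2}.
    \end{equation}

    Split $\dd/\dd t=\cL_0+\cL_1$ according to the two terms in \eqref{eq: modes}. Then
    \[
        \cL_0\,\overline a^{\mm}a^{\mm'}=\imag\Delta(\mm-\mm')\,\overline a^{\mm}a^{\mm'}.
    \]
    The derivation $\cL_1$ raises the degree by two and satisfies $\|\cL_1f\|\le C\deg(f)\|f\|$, because Lemma~\ref{lem: linear} gives
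    \[
        \sup_j\sum_{j_2,j_3,j_4}|V(j,j_2,j_3,j_4)|\,\ed^{\max_l|j_l-j|/2}\le C .
    \]

    Let $\cP$ be the linear map that exchanges $\mm$ and $\mm'$.
    As $V$ is real, $\cL_1$ anticommutes with $\cP$ and turns real coefficients into imaginary ones.
    Starting from $f^{(1)}=J_y$, define for $1\le i\le n$
    \[
        u^{(i)}=\sum_{\substack{\mm\ne\mm'\\ d(\mm,\mm')\le n^3}}\frac{\imag f^{(i)}_{\mm,\mm'}}{\Delta(\mm-\mm')}\,\overline a^{\mm}a^{\mm'},
        \qquad f^{(i+1)}=\cL_1u^{(i)} .
    \]
    Both $f^{(i)}$ and $u^{(i)}$ have degree $2i+2$, so all the vectors $\mm-\mm'$ that occur belong to $\cK_n(y)$.
    If $f^{(i)}$ is $\cP$-odd with imaginary coefficients, then $u^{(i)}$ is $\cP$-even with real coefficients, and $f^{(i+1)}$ is again $\cP$-odd with imaginary coefficients.
    By Lemma~\ref{lem: current} and induction, this holds for all $i$.
    Thus $u^{(i)}$ is real-valued and $f^{(i)}_{\mm,\mm}=0$, so that $\cL_0u^{(i)}=-\Pi f^{(i)}$.
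    With $u_y=u^{(1)}+\dots+u^{(n)}$, we obtain
    \begin{equation}\label{eq: decomposition}
        \frac{\dd}{\dd t}(K_y+u_y)=\Pi f^{(n+1)}+\sum_{i=1}^{n+1}(1-\Pi)f^{(i)} .
    \end{equation}

    We have $\|f^{(1)}\|\le C$, $\|u^{(i)}\|\le\|f^{(i)}\|/\delta$ and $\|f^{(i+1)}\|\le Cn\|u^{(i)}\|$.
    For $n$ large, both $\|f^{(i)}\|$ and $\|u^{(i)}\|$ are therefore at most $(Cn/\delta)^i\le(\delta^{-3/2}/2)^i$.
    If $m_y\le\delta^3$, then \eqref{eq: pointwise} gives
    \[
        |u_y|\le m_y\sum_{i\ge1}\big(m_y^{1/2}/2\big)^i\le m_y^{3/2},
    \]
    and it bounds the right-hand side of \eqref{eq: decomposition} by
    \[
        \delta^{3(n+1)/2}+(n+1)\,\delta^{-3(n+1)/2}\,\ed^{-n^3/2}.
    \]
    By \eqref{eq: delta}, this is at most $\delta^n$ for $n$ large.
\end{proof}

\section{Concluding the Proofs}

To the order $n$, we attach the length and the time
\[
    R_n=\delta_n^{-4},\qquad T_n=\delta_n^{-n/2}.
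\]
Both increase with $n$.

\subsection{Bound on the Tail of the Packet}

\begin{lemma}\label{lem: tail}
    Let $l_*=\lceil p\rceil+1$.
    There are constants $n_0$ and $C$ such that, for all $n\ge\max(n_0,\rn^*)$, all $t\le T_n$ and all integers $R\ge R_n$,
    \[
        \sum_{j>3l_*R}|a_j(t)|^2\le C\big(R^{-1}\theta(R)+R^{-p-1}\big).
    \]
\end{lemma}

\begin{proof}
    Increasing $n$ if necessary, we may assume that $R<R_{n+1}$.
    Write $\delta=\delta_n$, $T=T_n$ and $D=n^7$.
    For $n_0$ large, we then have $\delta^{-4}\le R\le\delta^{-6}$, $D\ge D_0$ and $R\ge D^2$.
    Let
    \[
        N_l=\sup_{0\le t\le T}\ \sum_{j>3lR}|a_j(t)|^2 .
    \]

    \emph{Step 1: no lump gets beyond $3R$.}
    We apply Proposition~\ref{pro: maximum principle} with $\cY=\cY_n$, $\epsilon=\delta^4$ and $\eta=\delta^n$.
    If $y$ is $n$-non-resonant, we take $v_y=\max\{-\epsilon,\min\{\epsilon,u_y\}\}$, evaluated along the solution.
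    For the other points of $\cY_n$, we take $v_y=0$.

    Suppose that $y\in\cY_n$ and $t$ satisfy \eqref{eq: low density}.
    For $n_0$ large, $|y|\le C_0(R+T)\le\ed^{n^3}$, so $y$ is $n$-non-resonant. Moreover,
    \[
        m_y(t)\le2\mu_y(t)\le2C_0(n^7+1)\delta^4\le\delta^3 .
    \]
    Proposition~\ref{pro: expansion} gives $|u_y(t)|\le\delta^{9/2}<\epsilon$.
    Hence $v_y=u_y$ near $t$, and the derivative of $K_y+v_y$ at $t$ is at most $\eta$, as required.

    Choose $y\in\cY_n\cap[R,R+D)$.
    Proposition~\ref{pro: maximum principle} yields $K_y(t)\le C$ for $t\le T$, while $K_y\ge\gamma R\sum_{j>3R}|a_j|^2-C$ by \eqref{eq: K}.
    Therefore
    \begin{equation}\label{eq: N1}
        N_1\le C/R\le\delta^3 .
    \end{equation}

    \emph{Step 2: iteration.}
    Let $1\le l<l_*$ and choose $y\in\cY_n\cap[(3l+1)R,(3l+1)R+D)$.
    This point is $n$-non-resonant since $|y|\le\ed^{n^3}$, and $B_y$ lies to the right of $3lR$.
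    By \eqref{eq: N1}, $m_y\le N_l\le\delta^3$ on the whole interval $[0,T]$.
    Integrating the bound of Proposition~\ref{pro: expansion} and using \eqref{eq: a priori K}, we get
    \[
        K_y(t)\le C\theta(R)+2N_l+\delta^{n/2},\qquad t\le T.
    \]
    By \eqref{eq: K} and \eqref{eq: sites and modes}, we also have
    \[
        K_y(t)\ge\gamma R\sum_{j>3(l+1)R}|a_j(t)|^2-C\big(N_l+\ed^{-R}\big).
    \]
    Now $\ed^{-R}\le\theta(R)$, and $\delta^{n/2}\le R^{-p}$ if $n_0\ge12p$. Thus
    \[
        N_{l+1}\le\frac CR\big(N_l+\theta(R)+R^{-p}\big).
    \]
    Iterating from \eqref{eq: N1} up to $N_{l_*}$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{th: main}}

Let $n\ge\max(n_0,\rn^*)$ and $t\le T_n$.
We apply Lemma~\ref{lem: tail} to $R=2^i\lceil R_n\rceil$ for all $i\ge0$ and sum over these values:
\[
    \sum_{j>0}j^p|a_j(t)|^2\le CR_n^p+C\sum_R\big(R^{p-1}\theta(R)+R^{-1}\big)\le CR_n^p .
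\]
In the last step we used $\sum_RR^{p-1}\theta(R)\le C+C\sum_j|j|^p|a_j(0)|^2\le C$.
The reflected disorder in \eqref{eq: reflection} also satisfies the assumptions of the theorem.
We take a constant $C_1$ that suits both laws, and replace $\rn^*$ by the larger of the two random integers.
By \eqref{eq: right moment}, we then have
\begin{equation}\label{eq: final}
    q_p(t)\le CR_n^p\qquad\text{for }n\ge\max(n_0,\rn^*)\text{ and }t\le T_n .
\end{equation}

Set $\rt^*=\max(16,T_{\rn^*})$.
This variable does not involve $g$ or the initial condition.
Since $\ln T_n=\frac12C_1n^2\ln^2n$ and $\Proba(\rn^*>n)\le C\ed^{-cn^4}$, all its moments are finite.

Given $t\ge\rt^*$, let $n$ be the smallest integer such that $n\ge n_0$ and $T_n\ge t$.
Then $n\ge\rn^*$, so \eqref{eq: final} applies.
By minimality, $n\ln n\le C\sqrt{\ln t}$, and therefore
\[
    \ln R_n=4C_1n\ln^2n\le C\sqrt{\ln t}\,\ln\ln t .
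\]
Together with \eqref{eq: final}, this is the claimed bound. \qed

\subsection{The Clean Ladder}\label{sec: clean}

We finally prove Theorem~\ref{th: clean}. Let $\omega=0$.
By \eqref{eq: sites and modes}, the norms $\|\psi\|_4$ and $\|a\|_4$ are equivalent.
The latter is constant if $g=0$, so we assume $g\ne0$.
The variables $b_j=\ed^{\imag E_jt}a_j$ solve $\imag\,\dd b/\dd t=\nabla_{\overline b}U$, with
\[
    U(t,b)=\frac g2\Big\|\sum_j\ed^{-\imag E_jt}b_j\varphi_j\Big\|_4^4 .
\]
By \eqref{eq: covariance}, $E_j=E_0+Fj$, so $U$ has period $\tau=2\pi/F$ in time.
We denote averages over a period by $\langle\cdot\rangle$.
As $U$ has a fixed sign,
\begin{equation}\label{eq: coercive}
    c\|b\|_4^4\le|\langle U\rangle(b)|\le C\|b\|_4^4 .
\end{equation}

Our goal is the inequality
\begin{equation}\label{eq: goal clean}
    \|b(t)\|_4\ge c\min\big\{\|b(0)\|_4,\ (\ln(2+t))^{-1/2}\big\}.
\end{equation}
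It suffices to prove it for the Hamiltonian $U$ restricted to the modes $|j|\le N$, with $c$ independent of $N$.
Indeed, the vector field is Lipschitz on the unit ball of $\ell^2$, uniformly in time, so the truncated solutions converge in $\ell^2$ at each time as $N\to\infty$.
From now on we work with such a truncation.

\begin{lemma}\label{lem: averaging}
    There are constants $c,C$, independent of $N$, such that, if $r\le c$ and $\|b\|_4\le r$ on a time interval $[t_1,t_2]$, then
    \[
        \big|\langle U\rangle(b(t_2))-\langle U\rangle(b(t_1))\big|\le Cr^6\big(1+(t_2-t_1)\ed^{-c/r^2}\big).
    \]
\end{lemma}

\begin{proof}
    We run Neishtadt's scheme \cite{Neishtadt} in the $\ell^4$ norm.
    Treat $b$ and $\overline b$ as independent complex variables, and give $z=(b,\overline b)$ the maximum of the two $\ell^4$ norms.
    For a function $f(t,z)$ that is $\tau$-periodic in $t$ and holomorphic on the ball $\mathbb B_s$ of radius $s$, let $\|f\|_s$ be the supremum of the dual norm of $\dd_zf$.
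    Since $\|\cdot\|_4\le\|\cdot\|_{4/3}$, the Hamiltonian vector field of $f$ is bounded by $\|f\|_s$ on $\mathbb B_s$.

    We have $\|U\|_{4r}\le\epsilon:=Cr^3$.
    Set $\sigma=20\tau\epsilon$, $n=\lfloor r/(2\sigma)\rfloor\ge c/r^2$ and $s_i=4r-2i\sigma$, so that $s_n\ge3r$.
    For $0\le i\le n$, we construct canonical variables in which the Hamiltonian is $U_i=Z_i+f_i$, where $Z_i$ is independent of time and
    \[
        \|f_i\|_{s_i}\le2^{-i}\epsilon,\qquad\|Z_i\|_{s_i}\le(2-2^{1-i})\epsilon .
    \]
    We start with $Z_0=0$ and $f_0=U$.
    Given $U_i$ with $i<n$, let $\chi(t)=\int_0^t(f_i-\langle f_i\rangle)\,\dd t'$.
    This function is periodic and $\|\chi\|_{s_i}\le2^{1-i}\tau\epsilon$.
    Let $\Psi^\lambda$ be the Hamiltonian flow of $\chi(t)$, at frozen $t$.
    For $|\lambda|\le1$, it moves the points of $\mathbb B_{s_i-\sigma}$ by at most $2^{1-i}\tau\epsilon<\sigma$.
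    After the substitution $z=\Psi^1(z')$, the Hamiltonian is $U_i\circ\Psi^1-\int_0^1\partial_t\chi\circ\Psi^\lambda\,\dd\lambda$.
    This equals $Z_{i+1}+f_{i+1}$ with
    \[
        Z_{i+1}=Z_i+\langle f_i\rangle,\qquad
        f_{i+1}=(U_i\circ\Psi^1-U_i)-\int_0^1(\partial_t\chi\circ\Psi^\lambda-\partial_t\chi)\,\dd\lambda .
    \]
    The mean value inequality gives $|f_{i+1}|\le10\tau2^{-i}\epsilon^2$ on $\mathbb B_{s_i-\sigma}$.
    Cauchy's estimate then gives $\|f_{i+1}\|_{s_{i+1}}\le10\tau2^{-i}\epsilon^2/\sigma=2^{-i-1}\epsilon$, which closes the induction.

    Altogether, the inverse substitutions move the points of $\mathbb B_{2r}$ by at most $4\tau\epsilon<r$.
    In the final variables, the trajectory $z'(t)$ is thus defined and lies in $\mathbb B_{3r}$ for $t\in[t_1,t_2]$.
    Since $Z_n=\langle U\rangle+\sum_{1\le i<n}\langle f_i\rangle$, we have $|Z_n(z'(t))-\langle U\rangle(b(t))|\le C\epsilon^2$.
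    Only $f_n$ contributes to the time derivative of $Z_n(z'(t))$, which is therefore at most $2^{1-n}\epsilon^2$ in absolute value.
    The lemma follows.
\end{proof}

We conclude with a last-exit argument, as in \cite{DGHH}.
Fix $t$ and let
\[
    r=\min\big\{\|b(0)\|_4,\ c_2(\ln(2+t))^{-1/2}\big\},
\]
where the constant $c_2$ is so small that Lemma~\ref{lem: averaging} applies and $t\ed^{-c/r^2}\le1$.
If $\|b(t)\|_4\ge r$, there is nothing to prove.
Otherwise, let $t_1$ be the last time before $t$ at which $\|b\|_4=r$.
Lemma~\ref{lem: averaging} on $[t_1,t]$ and \eqref{eq: coercive} give $C\|b(t)\|_4^4\ge cr^4-Cr^6$.
For $c_2$ small enough, this implies $\|b(t)\|_4\ge cr$.
This proves \eqref{eq: goal clean}, and hence Theorem~\ref{th: clean}. \qed

\end{document}
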